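\documentclass[11pt,leqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{\mathbb R}^n}
\def\cc{{\mathbb C}}
\def\zz{{\mathbb Z}}
\def\nn{{\mathbb N}}
\def\TT{{\mathbb T}}
\def\ca{{\mathcal A}}
\def\cb{{\mathcal B}}
\def\cm{{\mathcal M}}
\def\ct{{\mathcal T}}
\def\ii{{\mathrm i}}
\def\ez{\varepsilon}
\def\ls{\lesssim}
\def\com{\complement}
\newcommand{\ord}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

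\begin{document}

\title{\bf\Large Sharp $L^\infty$-Truncations of $\ca$-Free Fields
and Their Applications
\footnotetext{\hspace{-0.35cm} 2020 {\it Mathematics Subject Classification}.
Primary 49J45; Secondary 42B25, 35E20.
\endgraf {\it Key words and phrases.} Lipschitz truncation, constant rank
operator, anisotropic dilation, Calder\'on--Zygmund decomposition,
quasiconvex hull, Young measure.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $\ca$ be a differential operator with constant coefficients and
constant rank which is homogeneous with respect to isotropic or anisotropic
dilations, let $K$ be a compact convex set and let $\ez\in(0,\infty)$.
It is proved that an $\ca$-free field $u$ on $\rn$ or $\TT^n$ can be changed,
on a set of measure at most a constant multiple of $\int\dist(u,K)$, into an
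$\ca$-free field with values in the $\ez$-neighborhood of $K$.
This extends the truncation theorems of Zhang and M\"uller from gradients to
all constraints of constant rank. The case of a ball proves a conjecture of
Behn, Gmeineder and Schiffer, under a weaker hypothesis than conjectured.
Two counterexamples delimit the theorem. It fails for gradients and a compact
polyconvex set of $6\times2$ matrices, which answers in the negative a
question raised by M\"uller in 1999, and it fails for a ball and a first
order operator of non-constant rank on $\TT^4$. As applications, the
$\ca$-quasiconvex hull of a compact set is shown to be independent of the
exponent $p\in[1,\infty]$, and $\ca$-free Young measures supported in $K$ are
shown to be generated by $\ca$-free sequences which approach $K$ uniformly.}
\end{minipage}
\end{center}

\section{Introduction\label{s1}}

The truncation of Sobolev functions on level sets of maximal functions goes
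back to Liu \cite{l77} and to Acerbi and Fusco \cite{af84}. Zhang \cite{z92}
drew from it a statement which has become a basic tool of the vectorial
calculus of variations: if the gradients of a sequence of maps approach a
ball in $L^1$, then the maps can be changed on sets of vanishing measure so
that their gradients become uniformly bounded. In 1999, M\"uller \cite{m99}
found the sharp form of this result. If $K$ is a compact convex set of
matrices and $\int_{\rn}\dist(\nabla f_j,K)\to0$, then there exist Lipschitz
maps $g_j$ such that
\begin{equation}\label{e1.1}
\|\dist(\nabla g_j,K)\|_{L^\infty(\rn)}\to0
\quad\text{and}\quad|\{f_j\ne g_j\}|\to0.
\end{equation}
He posed the problem of whether the convexity of $K$ can be weakened to
quasiconvexity.

On the other hand, many fields of continuum mechanics are not gradients but
satisfy some other linear system $\ca u=0$; they are then called
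\emph{$\ca$-free}. Since the work of Murat \cite{mu81} and of Fonseca and
M\"uller \cite{fm99}, the standard hypothesis has been that the symbol of
$\ca$ has constant rank. This theory rests on the $L^p$ boundedness of the
projection onto $\ca$-free fields, which is lost for $p=1$ and $p=\infty$.
At these endpoints one needs an analogue of Zhang's lemma: given an
$\ca$-free $u\in L^1$ and $\lambda\in(0,\infty)$, find an $\ca$-free $v$ with
\begin{equation}\label{e1.2}
\|v\|_{L^\infty}\le C\lambda\quad\text{and}\quad
\lambda|\{u\ne v\}|+\|u-v\|_{L^1}\le C\int_{\{|u|>\lambda\}}|u|.
\end{equation}

Such results have been obtained one operator at a time. Solenoidal Lipschitz
truncations were constructed in \cite{bdf12,bds13}. Schiffer \cite{s22}
proved \eqref{e1.2} for closed differential forms. Behn, Gmeineder and
Schiffer \cite{bgs23} proved it for divergence-free symmetric $3\times3$
matrix fields, thereby settling a question of Conti, M\"uller and Ortiz
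\cite{cmo20} on quasiconvex hulls. They conjectured that \eqref{e1.2} holds
for operators whose rank is constant over $\cc^n\setminus\{0\}$. As for the
sharp form \eqref{e1.1}, Gallenm\"uller \cite{g21} extended it to fields
having potentials of order one or two, under the extra assumption that the
highest derivatives of the potentials are uniformly bounded. If one gives up
both the sharp range of $v$ and the bound on $|\{u\ne v\}|$, the question
becomes one of $K$-closedness in interpolation theory, for which there is a
duality method of Bourgain \cite{b92}; see also \cite{kk13}.

To the best of our knowledge, both \eqref{e1.2} and the analogue of
\eqref{e1.1} have remained open for general operators of constant rank. The
obstacle is easy to describe. By a theorem of Rai\c t\u a \cite{r19}, one can
write $u=\cb w$ with a differential operator $\cb$, and one may try to
truncate the potential $w$. But the highest derivatives of $w$ are singular
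integrals of $u$. They can be unbounded even when $|u|\le\lambda$, in which
case \eqref{e1.2} allows no change at all.

In this article we prove both statements for all operators of constant rank
over $\rn\setminus\{0\}$, including anisotropic ones, and we solve M\"uller's
problem in the negative. The construction takes its anisotropic setting from, and resembles in outline, the decomposition by
which Liu, Yang and Yuan \cite[proof of Theorem 3.6]{lyy16}, building on
\cite{frs74,b03}, obtain the atoms of anisotropic Hardy--Lorentz spaces. They
mollify a distribution, cut the mollified function along the Whitney geometry
of a level set of the maximal function of the \emph{original} distribution,
bound the good parts independently of the mollification, and pass to the
limit. We make every step of our construction respect the constraint. In place of
local polynomial approximations we use a telescoping series of local averages
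of $u$, each term of which has a potential that is again a smooth local
average of $u$. We cut off these potentials one scale at a time. At any given
point, only one scale meets the derivatives of its cut-off function, and so
no singular integral appears.

Some ingredients have other sources. Cutting a reproducing formula along a
level set is an idea of Calder\'on \cite{c77}, and reproducing formulas were
used for exact forms in Hardy spaces by Lou and McIntosh \cite{lm05}.
M\"uller \cite{m99} used averages at a slowly varying scale in order to stay
close to a convex set.

The rest of the article has four sections.

In Section \ref{s2}, we fix the class of operators and construct a compactly
supported, almost positive reproducing formula adapted to $\ca$ (see Lemma
\ref{l2.5} below).

Section \ref{s3} contains the truncation theorem (see Theorem \ref{t3.2}
below). It yields \eqref{e1.2}, and hence the conjecture of \cite{bgs23} (see
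Corollary \ref{c3.3} below), as well as the analogue of \eqref{e1.1} and a
version with boundary values (see Theorem \ref{t3.5} below).

In Section \ref{s4}, we test the two hypotheses. Convexity cannot be weakened
to quasiconvexity, or even to polyconvexity (see Theorem \ref{t4.4} below),
and the rank condition cannot be omitted (see Theorem \ref{t4.7} below).

In Section \ref{s5}, we apply the truncation to quasiconvex hulls and Young
measures (see Theorems \ref{t5.2} and \ref{t5.4} below).

We end with the notation. Let $\nn:=\{1,2,\ldots\}$ and $\TT^n:=\rn/\zz^n$;
functions on $\TT^n$ are identified with periodic functions on $\rn$. We
write $\mathbf 1_E$ for the indicator of a set $E$ and $E^\com$ for its
complement. Vectors and matrices carry the Euclidean norm, to which $\dist$
and $\diam$ refer. The relation $f\ls g$ means $f\le Cg$, where $C$ depends
only on the operator and the dilations, and $C_{(\alpha)}$ denotes a constant
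which may also depend on $\alpha$. Compact sets are assumed to be non-empty.

\section{Operators of constant rank\label{s2}}

In this section, we describe the operators under consideration and construct
the kernels used in the truncation.

Fix $\vec a=(a_1,\ldots,a_n)\in\nn^n$ and let $\nu:=a_1+\cdots+a_n$. For
$t\in(0,\infty)$, $x\in\rn$ and a multi-index $\alpha$, let
$$t^{\vec a}x:=(t^{a_1}x_1,\ldots,t^{a_n}x_n),\qquad
\rho(x):=\max_i|x_i|^{1/a_i},\qquad\ord\alpha:=\sum_ia_i\alpha_i.$$
Then $\rho(x-y)$ is a metric whose open balls satisfy $|B(x,r)|=2^nr^\nu$.
We write $\rho(x,E)$ for the distance from $x$ to $E$ in this metric, with
$\rho(x,\emptyset):=\infty$. For a convolution kernel $\varphi$ and
$k\in\zz$, let
$$\varphi_k(x):=2^{-k\nu}\varphi\big((2^{-k})^{\vec a}x\big),
\quad\text{so that}\quad
\partial^\alpha(\varphi_k)=2^{-k\ord\alpha}(\partial^\alpha\varphi)_k.$$
This dilation extends to distributions and fixes the Dirac mass $\delta$.

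For $h\ge0$, let $\cm h(x):=\sup_{r>0}|B(x,r)|^{-1}\int_{B(x,r)}h$. The sets
$\{\cm h>\lambda\}$ are open. By the weak type $(1,1)$ inequality and
$(\cm h)^p\le\cm(h^p)$,
\begin{equation}\label{e2.1}
\lambda|\{\cm h>\lambda\}|^{1/p}\ls\|h\|_{L^p},\qquad p\in[1,\infty).
\end{equation}
The same holds on $\TT^n$, because the mean of a periodic $h$ over a ball of
radius at least $1$ is at most $2^n\int_{\TT^n}h$.

A polynomial is called \emph{homogeneous of degree $d$} if it is a linear
combination of monomials $\zeta^\alpha$ with $\ord\alpha=d$. We use the same
letter for a matrix $P$ of polynomials and for the operator $P(\partial)$.

\begin{definition}\label{d2.1}
Let $\ca\ne0$ be a matrix of real polynomials with $N$ columns such that, for
each $i$, the entries of the $i$-th row are homogeneous of some degree
$d_i\in\nn$. The operator $\ca$ has \emph{constant rank} if the rank of the
complex matrix $\ca(\ii\xi)$ is the same for all $\xi\in\rn\setminus\{0\}$.
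A field $u\in L^1_{\rm loc}(D;\rr^N)$ on an open set $D$ is
\emph{$\ca$-free} if $\ca u=0$ in the sense of distributions on $D$.
\end{definition}

\begin{remark}\label{r2.2}
For $\vec a=(1,\ldots,1)$, this is the usual condition of \cite{mu81,fm99}.
It covers the curl, the exterior derivative and the divergence of symmetric
matrix fields in every dimension. An anisotropic example is
$\ca(f,\sigma):=\partial_tf-\sum_{i,j}\partial_i\partial_j\sigma_{ij}$, with
weight $2$ for $t$ and weight $1$ for the other variables.
\end{remark}

In Sections \ref{s2}, \ref{s3} and \ref{s5}, $\ca$ is a fixed operator of
constant rank. The first lemma is a variant of the existence of potentials
\cite{r19}. We include a proof, since the rows may have different anisotropic
degrees.

\begin{lemma}\label{l2.3}
There exist $\ell\in\nn$, a real polynomial $Q$ and an $N\times N$ matrix
$\cb$ of real polynomials, all homogeneous of degree $\ell$, such that
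\begin{enumerate}
\item[{\rm(i)}] $Q(\ii\xi)>0$ for all $\xi\in\rn\setminus\{0\}$;
\item[{\rm(ii)}] $\ca\cb=0$;
\item[{\rm(iii)}] $\cb U=QU$ on every open set on which $\ca U=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\ge1$ be the rank. Consider the pairs $(I,J)$ of a set $I$ of $s$ rows
and a set $J$ of $s$ columns for which $\Delta_{IJ}:=\det\ca_{IJ}$ is not the
zero polynomial. Let $\ca_I$ consist of the rows in $I$, and let $E_J$ be the
coordinate inclusion, so that $\ca_IE_J=\ca_{IJ}$. Put
$$\cb_{IJ}:=\Delta_{IJ}\,{\rm Id}-E_J\adj(\ca_{IJ})\ca_I.$$
Both $\Delta_{IJ}$ and $\cb_{IJ}$ are homogeneous of degree
$d_I:=\sum_{i\in I}d_i$, and $\ca_I\cb_{IJ}=0$. If
$\Delta_{IJ}(\ii\xi)\ne0$, the rows of $\ca_I(\ii\xi)$ span the row space of
$\ca(\ii\xi)$. Thus $\ca\cb_{IJ}$ vanishes on a non-empty open subset of
$\ii\rn$, and hence identically.

Let $\ell$ be a common multiple of the numbers $2d_I$, and set
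$$R_{IJ}(\zeta):=\Delta_{IJ}(\zeta)^{\frac\ell{2d_I}-1}
\Delta_{IJ}(-\zeta)^{\frac\ell{2d_I}},\qquad
Q:=\sum_{I,J}R_{IJ}\Delta_{IJ},\qquad\cb:=\sum_{I,J}R_{IJ}\cb_{IJ}.$$
Then (ii) holds. We have
$Q(\ii\xi)=\sum_{I,J}|\Delta_{IJ}(\ii\xi)|^{\ell/d_I}$, which gives (i) by
the rank condition. Finally, $Q\,{\rm Id}-\cb$ is a polynomial matrix times
$\ca$, which gives (iii).
\end{proof}

By the Leibniz rule, there are constant matrices $c_{\alpha,\beta}$ such
that, for smooth scalar $\chi$,
\begin{equation}\label{e2.2}
\cb(\chi U)=\chi\,\cb U+
\sum_{\ord\alpha+\ord\beta=\ell,\ \beta\ne0}
(\partial^\beta\chi)\,c_{\alpha,\beta}\,\partial^\alpha U.
\end{equation}

\begin{lemma}\label{l2.4}
There exist real functions $\Phi\in C_c^\infty(B(0,1/16))$ and
$\Psi\in C_c^\infty(B(0,1/8))$ such that $\int\Phi=1$ and
$Q\Psi=\Phi-\Phi_1$. Moreover, the function
\begin{equation}\label{e2.3}
G:=\sum_{k<0}2^{k\ell}\Psi_k
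\end{equation}
is supported in $B(0,1/16)$ and satisfies $QG=\delta-\Phi$,
$2^\ell G_1-G=\Psi$ and $\partial^\alpha G\in L^1(\rn)$ for
$\ord\alpha<\ell$.
\end{lemma}

\begin{proof}
By homogeneity,
$|\partial_\xi^\alpha[Q(\ii\xi)]|\le C_{(\alpha)}
\rho(\xi)^{-\ord\alpha}Q(\ii\xi)$. A polynomial whose derivatives of positive
order are negligible compared with it at infinity defines a hypoelliptic
operator \cite[Section 11.1]{h83}: a distribution $f$ is smooth on every open
set on which $Qf$ is smooth. In particular, a real fundamental solution $E$
of $Q$ is smooth away from $0$.

Let $H:=\eta E$, where $\eta\in C_c^\infty(B(0,1/16))$ is real and equals $1$
near $0$. Then $\Phi:=\delta-QH$ belongs to $C_c^\infty(B(0,1/16))$, and
$\int\Phi=1$ because $Q$ has no constant term. The distribution
$\Psi:=2^\ell H_1-H$ is supported in $B(0,1/8)$ and satisfies
$Q\Psi=\Phi-\Phi_1$, so it is smooth.

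The series \eqref{e2.3} converges in $L^1(\rn)$ together with its derivatives
$\partial^\alpha$ for $\ord\alpha<\ell$. Since
$Q(2^{k\ell}\Psi_k)=\Phi_k-\Phi_{k+1}$, we get $QG=\delta-\Phi$. The
remaining assertions are read off from \eqref{e2.3}.
\end{proof}

The kernel $\Phi$ need not be non-negative, so convolution with it does not
preserve convex sets. We now correct this up to a small error. Fix an even,
non-negative $\theta\in C_c^\infty(B(0,1/16))$ with $\int\theta=1$.

\begin{lemma}\label{l2.5}
For every $m\in\nn$, there exist real functions
$\phi\in C_c^\infty(B(0,1/8))$ and $\psi\in C_c^\infty(B(0,1/4))$ such that
$\int\phi=1$, $Q\psi=\phi-\phi_1$ and, whenever $\ord\alpha<\ell$,
\begin{equation}\label{e2.4}
\|\phi-\theta_{-m}\|_{L^1}+\|\partial^\alpha\psi\|_{L^1}\ls2^{-m},\qquad
\|\phi\|_{L^\infty}+\|\partial^\alpha\psi\|_{L^\infty}\ls2^{m\nu}.
\end{equation}
\end{lemma}

\begin{proof}
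Define
$$\phi:=\theta_{-m}+\Phi-\Phi*\theta_{-m},\qquad g:=G-G*\theta_{-m},\qquad
\psi:=2^\ell g_1-g.$$
The supports are as stated and $\int\phi=1$. From
$Qg=(\delta-\Phi)*(\delta-\theta_{-m})=\delta-\phi$ we obtain
$Q\psi=\phi-\phi_1$. By Lemma \ref{l2.4},
$$\psi=\Psi-2^\ell(G*\theta_{-m})_1+G*\theta_{-m}.$$
Hence $\psi$ is smooth, and the second estimate in \eqref{e2.4} follows from
$\partial^\alpha G\in L^1$ and $\|\theta_{-m}\|_{L^\infty}\ls2^{m\nu}$.

Since $\theta$ is even and all $a_i\ge1$, Taylor's formula gives
$\|f-f*\theta_{-s}\|_{L^1}\le C_{(f)}\min\{1,4^{-s}\}$ for
$f\in C_c^\infty(\rn)$ and $s\in\zz$. With $f=\Phi$, this bounds
$\phi-\theta_{-m}$. With $f=\partial^\alpha\Psi$, it gives
\begin{align*}
\|\partial^\alpha\psi\|_{L^1}\ls\|\partial^\alpha g\|_{L^1}
&\le\sum_{k<0}2^{k(\ell-\ord\alpha)}
\|\partial^\alpha\Psi-(\partial^\alpha\Psi)*\theta_{-m-k}\|_{L^1}\\
&\ls\sum_{k<0}2^k\min\{1,4^{-m-k}\}\ls2^{-m}.\qedhere
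\end{align*}
\end{proof}

\section{Truncations of $\ca$-free fields\label{s3}}

In this section, we truncate first a single field and then a sequence of
fields.

\subsection{Truncation of a single field}

The construction is contained in the following proposition, in which $F$
plays the role of the good set.

\begin{proposition}\label{p3.1}
There exists a positive constant $C_0$, depending only on $\ca$ and $\vec a$,
with the following property. Let $u$ be $\ca$-free on an open set
$D\subset\rn$, and let $K\subset\rr^N$ be a compact convex set of diameter
$R$. Let $h:=\dist(u,K)$ on $D$ and $h:=0$ on $D^\com$. Suppose that
$m\in\nn$, $\lambda\in(0,\infty)$ and $F\subset\rn$ is a non-empty closed set
on which $\cm h\le\lambda$. Then, on the open set
$$D':=\{x\in D:\ \rho(x,F)<\rho(x,D^\com)\},$$
there exists an $\ca$-free field $v$ such that $v=u$ almost everywhere on
$F\cap D$ and
\begin{equation}\label{e3.1}
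\dist(v,K)\le C_0\big(2^{-m}R+2^{m\nu}\lambda\big)
\quad\text{almost everywhere on }D'.
\end{equation}
If $D=\rn$ and both $u$ and $F$ are periodic, then $v$ is periodic and has
the same mean as $u$.
\end{proposition}

\begin{proof}
Constants are $\ca$-free, so we may assume that $0\in K$. Let $\phi$ and
$\psi$ be as in Lemma \ref{l2.5}, and write $\sigma(x):=\rho(x,F)$ and
$\tau:=2^{-m}R+2^{m\nu}\lambda$. The proof has three steps.

\emph{Step 1. One scale.} For $k\in\zz$, let
$D^{(k)}:=\{x:\ \rho(x,D^\com)>2^{k-1}\}$. The kernels $\phi_k$, $\phi_{k+1}$
and $\psi_k$ are supported in $B(0,2^{k-2})$. Therefore $\phi_k*u$,
$\phi_{k+1}*u$ and
$$U^{(k)}:=2^{k\ell}\psi_k*u$$
are smooth and $\ca$-free on $D^{(k)}$. By Lemmas \ref{l2.3}(iii) and
\ref{l2.5},
\begin{equation}\label{e3.2}
\cb U^{(k)}=QU^{(k)}=\phi_k*u-\phi_{k+1}*u\quad\text{on }D^{(k)}.
\end{equation}
We claim that, if $x\in D^{(k)}$ and $\sigma(x)\le2^{k+1}$, then
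\begin{equation}\label{e3.3}
\dist(\phi_k*u(x),K)+\dist(\phi_{k+1}*u(x),K)
+\sum_{\ord\alpha<\ell}2^{-k(\ell-\ord\alpha)}|\partial^\alpha U^{(k)}(x)|
\ls\tau.
\end{equation}
Indeed, $B(x,2^k)\subset B(y,2^{k+2})$ for some $y\in F$, and so
$\int_{B(x,2^k)}h\ls2^{k\nu}\lambda$. Write $u=u'+u''$, where $u'$ is the
nearest point projection of $u$ onto $K$. Then $|u'|\le R$ and $|u''|=h$. In
the identity
$$\phi_k*u=\theta_{k-m}*u'+(\phi-\theta_{-m})_k*u'+\phi_k*u'',$$
the first term on the right lies in $K$ by convexity. By \eqref{e2.4}, the
other two are bounded at $x$ by constant multiples of $2^{-m}R$ and
$2^{m\nu}\lambda$, respectively. The same argument applies to $\phi_{k+1}*u$.
Finally,
$$2^{-k(\ell-\ord\alpha)}\partial^\alpha U^{(k)}
=(\partial^\alpha\psi)_k*u'+(\partial^\alpha\psi)_k*u'',$$
and \eqref{e2.4} gives the same two bounds. This proves \eqref{e3.3}.

\emph{Step 2. The good parts of the mollified field.} Let
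$$\chi^{(k)}:=\mathbf 1_{\{\sigma>3\cdot2^{k-1}\}}*\theta_k.$$
Then $0\le\chi^{(k)}\le1$ and
$|\partial^\beta\chi^{(k)}|\ls2^{-k\ord\beta}$ for $\ord\beta\le\ell$. Since
$|\sigma(x)-\sigma(y)|\le\rho(x-y)$,
\begin{equation}\label{e3.4}
\chi^{(k)}=0\ \text{near }x\ \text{if }\sigma(x)\le2^k,\qquad
\chi^{(k)}=1\ \text{near }x\ \text{if }\sigma(x)\ge2^{k+1}.
\end{equation}
Every $x\in D'\setminus D^{(k)}$ has $\sigma(x)<2^{k-1}$. Hence
$\chi^{(k)}U^{(k)}$, extended by zero, is smooth on $D'$. For $J\in\zz$,
define
\begin{equation}\label{e3.5}
v^{(J)}:=\phi_J*u-\sum_{k\ge J}\cb\big(\chi^{(k)}U^{(k)}\big)
\quad\text{on }D'\cap D^{(J)}.
\end{equation}
The sum is locally finite, because $\sigma$ is locally bounded. By Lemma
\ref{l2.3}(ii), $v^{(J)}$ is $\ca$-free. We show that
\begin{equation}\label{e3.6}
\dist\big(v^{(J)}(x),K\big)\ls\tau\quad\text{for all }x\in D'\cap D^{(J)}.
\end{equation}

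\emph{Case 1:} $\sigma(x)\le2^J$. By \eqref{e3.4},
$v^{(J)}(x)=\phi_J*u(x)$, and \eqref{e3.3} applies with $k=J$.

\emph{Case 2:} $2^\kappa<\sigma(x)\le2^{\kappa+1}$ for an integer
$\kappa\ge J$. Then $x\in D^{(k)}$ for all $k\le\kappa$. Near $x$, we have
$\chi^{(k)}=1$ for $k<\kappa$ and $\chi^{(k)}=0$ for $k>\kappa$. By
\eqref{e3.2}, the terms with $k<\kappa$ in \eqref{e3.5} telescope. Using
\eqref{e2.2} for the term with $k=\kappa$, we find that, at $x$,
\begin{equation}\label{e3.7}
v^{(J)}=\big(1-\chi^{(\kappa)}\big)\phi_\kappa*u
+\chi^{(\kappa)}\phi_{\kappa+1}*u
-\sum_{\ord\alpha+\ord\beta=\ell,\ \beta\ne0}
\big(\partial^\beta\chi^{(\kappa)}\big)c_{\alpha,\beta}\,
\partial^\alpha U^{(\kappa)}.
\end{equation}
The first two terms form a convex combination, and $\dist(\cdot,K)$ is
convex. In the sum, the factor $2^{-\kappa\ord\beta}$ coming from the cut-off
function equals $2^{-\kappa(\ell-\ord\alpha)}$. Thus \eqref{e3.6} follows
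from \eqref{e3.3} with $k=\kappa$.

\emph{Step 3. The limit.} As $J\to-\infty$, the sets $D^{(J)}$ increase to
$D$. If $x\in D'\setminus F$, then $v^{(J)}(x)$ is eventually constant, since
the right-hand side of \eqref{e3.7} does not involve $J$. If $x\in F\cap D$,
then $v^{(J)}(x)=\phi_J*u(x)$, which tends to $u(x)$ for almost every such
$x$ by the differentiation theorem. Hence $v^{(J)}$ converges almost
everywhere on $D'$ to a field $v$ which equals $u$ on $F\cap D$. By
\eqref{e3.6}, $v$ satisfies \eqref{e3.1}, and the convergence is bounded, so
that $\ca v=0$ on $D'$.

In the periodic case, the sum in \eqref{e3.5} is finite and consists of
derivatives of periodic functions. Therefore each $v^{(J)}$, and hence $v$,
is periodic and has the mean of $u$.
\end{proof}

We come to the main theorem of the article.

\begin{theorem}\label{t3.2}
Let $\ca$ have constant rank. Let $K\subset\rr^N$ be compact and convex,
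$\ez\in(0,\infty)$, $\Lambda:=1+\ez^{-1}\diam K$ and $p\in[1,\infty)$. Let
$D$ be an open subset of $\rn$, or $D=\TT^n$, and let $u$ be $\ca$-free on
$D$ with $h:=\dist(u,K)\in L^p(D)$. Then there exist an open subset $\Omega$
of $\rn$ (respectively, of $\TT^n$), an open set $D'$ with
$D\setminus\Omega\subset D'\subset D$, and an $\ca$-free field $v$ on $D'$
such that
\begin{enumerate}
\item[{\rm(i)}] $\dist(v,K)\le\ez$ almost everywhere on $D'$;
\item[{\rm(ii)}] $v=u$ almost everywhere on $D\setminus\Omega$, and
$\ez|\Omega|^{1/p}\le C\Lambda^\nu\|h\|_{L^p(D)}$;
\item[{\rm(iii)}] $\|u-v\|_{L^p(D')}\le C\Lambda^{\nu+1}\|h\|_{L^p(D)}$;
\item[{\rm(iv)}] $D'=D$ if $D=\rn$ or $D=\TT^n$; otherwise, $D'$ contains all
$x$ with $\rho(x,D^\com)>|\Omega|^{1/\nu}$.
\end{enumerate}
Here $C$ depends only on $\ca$ and $\vec a$. If $D=\TT^n$ and $|\Omega|<1$,
then $\int_{\TT^n}v=\int_{\TT^n}u$.
\end{theorem}

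\begin{proof}
Let $m\in\nn$ be minimal with $C_02^{-m}\diam K\le\ez/2$, so that
$2^m\ls\Lambda$. Extend $h$ by zero (respectively, periodically), and put
$$\lambda:=\frac{\ez}{2C_02^{m\nu}},\qquad\Omega:=\{\cm h>\lambda\}.$$
The estimate in (ii) follows from \eqref{e2.1}. The set $F:=\Omega^\com$ can
be empty only when $D=\TT^n$; in that case let $v$ be a constant in $K$.
Otherwise, take $D'$ and $v$ from Proposition \ref{p3.1}. This gives (i),
(ii) and the assertion on the mean.

On $D'$, we have $|u-v|\le(h+\Lambda\ez)\mathbf 1_\Omega$, and so (ii)
implies (iii). If $D\subset\rn$, then $B(x,\rho(x,F))\subset\Omega$ shows
that $\rho(x,F)\le|\Omega|^{1/\nu}$. Together with the definition of $D'$,
this proves (iv).
\end{proof}

Taking $K:=\{z:\ |z|\le\lambda\}$, $\ez:=\lambda$ and $p:=1$, we obtain
\eqref{e1.2}.

\begin{corollary}\label{c3.3}
Let $\ca$ have constant rank, and let $D=\rn$ or $D=\TT^n$. For every
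$\ca$-free $u\in L^1(D)$ and $\lambda\in(0,\infty)$, there exists an
$\ca$-free field $v$ on $D$ such that
$$\|v\|_{L^\infty(D)}\le2\lambda\quad\text{and}\quad
\lambda|\{u\ne v\}|+\|u-v\|_{L^1(D)}\ls\int_{\{|u|>\lambda\}}|u|.$$
\end{corollary}

\begin{remark}\label{r3.4}
(i) An operator whose rank is constant over $\cc^n\setminus\{0\}$ satisfies
Definition \ref{d2.1}. Thus the isotropic case of Corollary \ref{c3.3} proves
the conjecture of \cite{bgs23}, and shows that no condition at complex
frequencies is needed. It contains \eqref{e1.2} for the operators treated in
\cite{s22,bgs23}.

(ii) For a general open set, one cannot take $D'=D$. If $\ca$ is the
Laplacian and $D$ is a ball, then a harmonic $v$ which agrees with $u$ on a
set of positive measure equals $u$, and $u\in L^1(D)$ may be unbounded.

(iii) We do not claim that the powers of $\Lambda$ in Theorem \ref{t3.2} are
optimal.
\end{remark}

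\subsection{Truncation of sequences}

We now extend \eqref{e1.1} to operators of constant rank.

\begin{theorem}\label{t3.5}
Let $\ca$ have constant rank and let $K\subset\rr^N$ be compact and convex.
Let $\{u_j\}_{j\in\nn}$ be $\ca$-free fields on $D$ with
$\int_D\dist(u_j,K)\to0$.
\begin{enumerate}
\item[{\rm(i)}] If $D=\rn$ or $D=\TT^n$, then there exist $\ca$-free fields
$v_j$ on $D$ such that $|\{u_j\ne v_j\}|\to0$ and
\begin{equation}\label{e3.8}
\|\dist(v_j,K)\|_{L^\infty(D)}\to0,\qquad\|u_j-v_j\|_{L^1(D)}\to0.
\end{equation}
\item[{\rm(ii)}] If $D\subset\rn$ is open and bounded and $u_j\to u$ in the
sense of distributions, then there exist $\ca$-free fields $v_j$ on $D$ which
satisfy \eqref{e3.8} and for which $v_j-u$ has compact support in $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\ez_j\in(0,1]$ tending to $0$ so slowly that
$\ez_j^{-\nu-1}\int_D\dist(u_j,K)\to0$. Theorem \ref{t3.2}, with $p=1$ and
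$\ez=\ez_j$, yields sets $\Omega_j$, $D_j'$ and $\ca$-free fields
$\widetilde u_j$ on $D_j'$ such that $|\Omega_j|\to0$ and
$\|u_j-\widetilde u_j\|_{L^1(D_j')}\to0$. This proves (i).

For (ii), note that the projections of $u_j$ onto $K$ converge to $u$
weakly-$*$ in $L^\infty(D)$. Hence $u\in K$ almost everywhere, and clearly
$\ca u=0$. The fields $f_j:=(\widetilde u_j-u)\mathbf 1_{D_j'}$ are uniformly
bounded and equal $u_j-u$ on $D\setminus\Omega_j$. Consequently,
\begin{equation}\label{e3.9}
\|f_j-(u_j-u)\|_{L^1(D)}\to0\quad\text{and}\quad
f_j\to0\ \text{weakly-$*$ in }L^\infty(\rn).
\end{equation}

Fix $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$, and $k\in\zz$ with
$\rho(\cdot,D^\com)>2^k$ on $\supp\eta$. With $G$ as in Lemma \ref{l2.4}, let
$W_j:=2^{k\ell}G_k*f_j$. For large $j$, Theorem \ref{t3.2}(iv) shows that
$\ca W_j=0$ near $\supp\eta$, and so
$\cb W_j=QW_j=f_j-\Phi_k*f_j$ there. By \eqref{e2.2},
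$$v_j^\eta:=u+\cb(\eta W_j)=(1-\eta)u+\eta\widetilde u_j+e_j,$$
where $e_j$ is a finite sum of terms, each a fixed test function times the
convolution of $f_j$ with one of the integrable kernels $\Phi_k$ and
$\partial^\alpha(G_k)$, $\ord\alpha<\ell$. These convolutions are
equicontinuous and, by \eqref{e3.9}, tend to $0$ pointwise. Thus $e_j\to0$
uniformly.

The field $v_j^\eta$ is $\ca$-free and equals $u$ off $\supp\eta$. By
convexity and \eqref{e3.9},
$$\|\dist(v_j^\eta,K)\|_{L^\infty(D)}\to0,\qquad
\limsup_{j\to\infty}\|v_j^\eta-u_j\|_{L^1(D)}
\le\|1-\eta\|_{L^1(D)}\diam K.$$
Letting $\eta\to1$ in $L^1(D)$ slowly with $j$, we obtain (ii).
\end{proof}

\section{Sharpness of the hypotheses\label{s4}}

In this section, we show by two independent examples that Theorem \ref{t3.5}
depends on both the convexity of $K$ and the rank condition.

\subsection{Quasiconvex sets}

A compact set of matrices is \emph{quasiconvex} if it is an intersection of
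sublevel sets of continuous quasiconvex functions. The zero set of a
non-negative polyconvex function has this property \cite{ba77,m99b}; we call
such a set \emph{polyconvex}. The set used below is a complex form of
\v Sver\'ak's three-wave construction \cite{sv92}, known as an example in the
theory of quasiconvex hulls (see \cite{m99b}). What we add is the rigidity of
its neighborhoods.

Fix unit vectors $\xi_1,\xi_2,\xi_3\in\rr^2$ with $\xi_1+\xi_2+\xi_3=0$.
Identify $\rr^6$ with $\cc^3$, so that a real $6\times2$ matrix is a triple
$X=(X_1,X_2,X_3)$ of vectors in $\cc^2$. For $z\in\cc^3$, let
$\Xi(z):=(z_1\xi_1,z_2\xi_2,z_3\xi_3)$, and put
$$T:=\{z\in\cc^3:\ |z_1|=|z_2|=|z_3|=1,\ z_1z_2z_3=1\},\qquad
S:=\Xi(T)\cup\{0\}.$$
The set $T\cup\{0\}$ is the solution set of $z_1z_2=\overline{z_3}$,
$z_2z_3=\overline{z_1}$, $z_3z_1=\overline{z_2}$, since these equations force
$|z_k|^2=z_1z_2z_3$ for each $k$. Write $Y\wedge Y':=Y_1Y_2'-Y_2Y_1'$ for
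$Y,Y'\in\cc^2$. Then $X\in S$ if and only if
\begin{equation}\label{e4.1}
X_k\wedge\xi_k=0,\qquad
X_k\wedge X_{k+1}-(\xi_k\wedge\xi_{k+1})\,
\overline{X_{k+2}\cdot\xi_{k+2}}=0\qquad(k\bmod3).
\end{equation}
The left-hand sides are linear combinations of the entries and the
$2\times2$ minors of the real matrix $X$. The sum of their squared moduli is
therefore polyconvex, and $S$ is a compact polyconvex set.

\begin{lemma}\label{l4.1}
Let $f:\rr^2\to\cc^3$ be Lipschitz with $\nabla f=\Xi(z)\in S$ almost
everywhere. Then either $z=0$ almost everywhere, or there exist $c\in T$ and
$\tau\in\rr$ such that $z_k(x)=c_ke^{\ii\tau\xi_k\cdot x}$ for $k=1,2,3$.
\end{lemma}

\begin{proof}
Since $\nabla f_k$ is a multiple of $\xi_k$, the function $f_k$ depends only
on $\xi_k\cdot x$, and so $z_k(x)=g_k(\xi_k\cdot x)$. We have
$|g_1(s)|=|g_2(t)|\in\{0,1\}$ for almost every $(s,t)$, and hence this
modulus is constant. Suppose that it is $1$. Then
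$g_1(s)g_2(t)=\overline{g_3(-s-t)}$, which gives
$g_1'\otimes g_2=g_1\otimes g_2'$ in the sense of distributions. Testing in
$t$ against a function $\zeta$ with $\int g_2\zeta=1$, we get
$g_1'=\gamma g_1$ for some $\gamma\in\cc$, and then $g_2'=\gamma g_2$. As
$|g_1|=1$, the number $\gamma$ is purely imaginary. The lemma follows.
\end{proof}

For a Lipschitz map $f:\rr^2\to\cc^3$, $x\in\rr^2$ and $r\in(0,\infty)$,
define the smooth functions
$$Z_k(x,r):=\frac1{2\pi}\int_{\rr^2}
(\nabla f_k\cdot\xi_k)(x+ry)\,e^{-|y|^2/2}\,dy.$$

\begin{lemma}\label{l4.2}
For every $\eta\in(0,1/2)$, there exists $\ez\in(0,1/4)$ with the following
property. If $\dist(\nabla f,S)\le\ez$ almost everywhere and
$|Z_1(x,r)|=e^{-1/2}$, then there is a sign $\varsigma\in\{-1,1\}$ such that,
at $(x,r)$ and for $k=1,2$,
\begin{equation}\label{e4.2}
Z_k\ne0,\qquad
\left|\frac{r\nabla_xZ_k}{Z_k}-\ii\varsigma\xi_k\right|\le\eta,\qquad
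\left|\frac{r\partial_rZ_k}{Z_k}+1\right|\le\eta.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, there is a sequence of counterexamples with $\ez\to0$. After
translating and rescaling, we may assume that $(x,r)=(0,1)$ and $f(0)=0$ for
all of them. Along a subsequence, the maps converge locally uniformly and
their gradients converge weakly-$*$ in $L^\infty$. By the weak continuity of
minors \cite{ba77}, the gradient of the limit satisfies \eqref{e4.1} almost
everywhere. The functions $Z_k$ and their first derivatives converge at
$(0,1)$. In particular, the limit is not constant, and Lemma \ref{l4.1} shows
that it has $Z_k(x,r)=c_ke^{\ii\tau\xi_k\cdot x}e^{-\tau^2r^2/2}$. From
$|Z_1(0,1)|=e^{-1/2}$ we get $\tau=\pm1$. Thus the limit satisfies
\eqref{e4.2} at $(0,1)$ with $\varsigma=\tau$ and with $0$ in place of
$\eta$. This is a contradiction.
\end{proof}

Lemma \ref{l4.2} says that an approximate solution has a local wavelength
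which varies slowly. To pass from $\Xi(T)$ to $0$, this wavelength would have
to shrink to zero. We now show that the fixed directions of the waves prevent
this.

\begin{proposition}\label{p4.3}
There exists $\ez_0\in(0,1/4)$ such that every Lipschitz map
$f:\rr^2\to\cc^3$ with $\dist(\nabla f,S)\le\ez_0$ almost everywhere
satisfies either $|\nabla f|\le\ez_0$ almost everywhere, or
$\dist(\nabla f,\Xi(T))\le\ez_0$ almost everywhere.
\end{proposition}

\begin{proof}
Let $\eta$ be a small absolute constant, fixed in Step 2, and let $\ez_0$ be
the corresponding number from Lemma \ref{l4.2}.

\emph{Step 1. The local wavelength.} Let
$\Sigma:=\{(x,r):\ |Z_1(x,r)|=e^{-1/2}\}$. Taking real parts in
\eqref{e4.2}, we see that, on $\Sigma$,
$$r\partial_r\log|Z_1|\le-1+\eta\quad\text{and}\quad
r\big|\nabla_x\log|Z_1|\big|\le\eta.$$
Hence, for each $x$, the function $|Z_1(x,\cdot)|$ takes the value $e^{-1/2}$
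at most once, and crosses it downwards. By the implicit function theorem,
$\Sigma$ is the graph of a smooth function $\varrho>0$ on an open set
$O\subset\rr^2$, and $|\nabla\varrho|\le2\eta$.

\emph{Step 2. $O$ is empty or equals $\rr^2$.} Suppose not. Then $O$ contains
an open disc $B$, with center $x_0$, which has a boundary point
$x_*\notin O$. The function $\varrho$ is Lipschitz on $B$. Its limit at $x_*$
is $0$, because $\Sigma$ is closed in $\rr^2\times(0,\infty)$. Therefore
\begin{equation}\label{e4.3}
\varrho(x)\le|x-x_*|\quad\text{for all }x\in B.
\end{equation}

For $k=1,2$, let $\vartheta_k$ be a smooth branch of
$\arg Z_k(x,\varrho(x))$ on $B$. Taking imaginary parts in \eqref{e4.2}, we
get $|\varrho\nabla\vartheta_k-\varsigma\xi_k|\le\eta+2\eta^2\le2\eta$. By
continuity, the sign $\varsigma$ is constant on $B$. Define
$\Theta:B\to\rr^2$ by $\xi_k\cdot\Theta=\varsigma\vartheta_k$, $k=1,2$. Then
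$|\varrho\nabla\Theta-{\rm Id}|\ls\eta$. Denoting by $\mu(x,y)$ the mean of
$1/\varrho$ over a segment $[x,y]\subset B$, we obtain
\begin{equation}\label{e4.4}
|\Theta(y)-\Theta(x)-\mu(x,y)(y-x)|\ls\eta\,\mu(x,y)|y-x|.
\end{equation}

Consider a right triangle in $B$ whose legs are in the ratio $1:1$ or $1:2$.
Let $e_1,e_2,e_3$ be its side vectors, with sum $0$, and let
$\mu_1,\mu_2,\mu_3$ be the corresponding means. The increments of $\Theta$
along the three sides add up to $0$, so \eqref{e4.4} gives
$$|(\mu_1-\mu_3)e_1+(\mu_2-\mu_3)e_2|\ls\eta\max_i\mu_i\,\max_i|e_i|.$$
As the shape of the triangle is fixed,
$\max_i\mu_i-\min_i\mu_i\ls\eta\max_i\mu_i$. We fix $\eta$ so small that this
implies $\max_i\mu_i\le\frac54\min_i\mu_i$.

For $j\ge0$, let $x_j:=x_*+2^{-j}(x_0-x_*)$. Obtain $y_j$ by moving from
$x_{j+1}$ a distance $|x_{j+1}-x_{j+2}|$ perpendicular to $x_0-x_*$. This is
half the distance from $x_{j+1}$ to $\partial B$, so $y_j\in B$. The
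triangles $x_jx_{j+1}y_j$ and $x_{j+2}x_{j+1}y_j$ are of the above kind and
share a side. Hence
$$\mu(x_{j+1},x_{j+2})\le\tfrac{25}{16}\,\mu(x_j,x_{j+1}).$$
But \eqref{e4.3} gives $\mu(x_j,x_{j+1})\ge2^j/|x_0-x_*|$ for all $j$. Since
$25/16<2$, this is a contradiction.

\emph{Step 3. The dichotomy.} For almost every $x$,
$Z_1(x,r)\to\nabla f_1(x)\cdot\xi_1$ as $r\to0$. If $O=\rr^2$, then
$|Z_1(x,r)|>e^{-1/2}$ for $r<\varrho(x)$. If $O=\emptyset$, then
$|Z_1|-e^{-1/2}$ has constant sign on $\rr^2\times(0,\infty)$. Thus either
$|\nabla f_1\cdot\xi_1|\ge e^{-1/2}$ almost everywhere, or
$|\nabla f_1\cdot\xi_1|\le e^{-1/2}$ almost everywhere. Since
$\ez_0<e^{-1/2}<1-\ez_0$, the proposition follows.
\end{proof}

The next theorem answers M\"uller's question.

\begin{theorem}\label{t4.4}
Let $n\ge2$ and $d\ge6$. There exist a compact polyconvex set
$K\subset\rr^{d\times n}$, constants $\ez_0,c\in(0,\infty)$ and uniformly
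Lipschitz maps $f_j:\rn\to\rr^d$, $j\ge4$, supported in the unit ball, such
that $\int_{\rn}\dist(\nabla f_j,K)\to0$, whereas
$$\big|\{x\in\rn:\ |x|<2,\ |\nabla f_j(x)-\nabla g(x)|\ge1\}\big|\ge c$$
for every $j$ and every Lipschitz map $g:\rn\to\rr^d$ with
$\dist(\nabla g,K)\le\ez_0$ almost everywhere. In particular, no sequence
$\{g_j\}$ satisfies \eqref{e1.1}.
\end{theorem}

\begin{proof}
Let $K$ be obtained from $S$ by adding zero rows and columns, and let $\ez_0$
be as in Proposition \ref{p4.3}. Write $x=(x',x'')\in\rr^2\times\rr^{n-2}$
and, with the last $d-6$ real components equal to zero, put
$$f_j(x):=\frac{\min\{1,\,j(1-|x|)_+\}}{\ii j}
\big(e^{\ii j\xi_1\cdot x'},e^{\ii j\xi_2\cdot x'},e^{\ii j\xi_3\cdot x'}\big).$$
These maps are uniformly Lipschitz. We have $\nabla f_j\in\Xi(T)$ for
$|x|<1-1/j$ and $\nabla f_j=0$ for $|x|>1$. Hence
$\int_{\rn}\dist(\nabla f_j,K)=O(1/j)$.

Let $g$ be as in the statement. For almost every $x''$ with $|x''|<1/2$,
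Proposition \ref{p4.3} applies to the first six components of $g(\cdot,x'')$.
All elements of $\Xi(T)$ have norm $\sqrt3>1+\ez_0$. Therefore, on that
plane, $|\nabla f_j-\nabla g|\ge1$ holds almost everywhere on one of the sets
$\{x':\ |x|<3/4\}$ and $\{x':\ 1<|x|<2\}$. Both have area at least
$5\pi/16$, and Fubini's theorem completes the proof.
\end{proof}

\begin{remark}\label{r4.5}
Theorem \ref{t4.4} also rules out the weaker conclusion in which
$|\{f_j\ne g_j\}|\to0$ is replaced by $\nabla f_j-\nabla g_j\to0$ in measure.
It does not decide M\"uller's question for $2\le d\le5$.
\end{remark}

\subsection{Operators of non-constant rank}

Write the points of $\TT^4$ as $(x,y,s,t)$. For
$w=(w_1,w_2,w_3,w_4)$, let
$$\ca_0w:=(\partial_sw_1-\partial_xw_2,\ \partial_sw_3-\partial_xw_4,\
\partial_tw_1-\partial_yw_3,\ \partial_tw_2-\partial_yw_4).$$
The symbol of $\ca_0$ has rank $3$ in general, and rank $2$ at the non-zero
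points of two coordinate planes. The operator annihilates the fields
$${\mathcal D}f:=(\partial_x\partial_yf,\ \partial_s\partial_yf,\
\partial_x\partial_tf,\ \partial_s\partial_tf).$$
Our example combines a trace estimate with the rectangles of Bohr's
construction (see \cite{sa35}). Traces were used as an obstruction to
interpolation with $W^{r,\infty}$ by Curc\u a \cite{cu24}.

\begin{lemma}\label{l4.6}
Let $w$ be a smooth $\ca_0$-free field on $\TT^4$ and let $b,c\in\nn$. Let
$P\subset(0,1)^2$ be a closed rectangle in the variables $(s,t)$, with center
$(s_0,t_0)$ and side lengths $1/b$ and $1/c$, respectively. Then
$$\left|\int_{\TT^2}w_1(x,y,s_0,t_0)e^{-2\pi\ii(bx+cy)}\,dx\,dy\right|
\ls\frac1{|P|}\int_{\TT^2\times P}|w|.$$
\end{lemma}

\begin{proof}
Let $\gamma_i(s,t)$ be the Fourier coefficient of $w_i(\cdot,\cdot,s,t)$ at
$(b,c)$. The constraint gives
$$\partial_s\gamma_1=2\pi\ii b\gamma_2,\qquad
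\partial_t\gamma_1=2\pi\ii c\gamma_3,\qquad
\partial_s\partial_t\gamma_1=-4\pi^2bc\gamma_4.$$
It remains to apply to $\gamma_1$, in each variable, the inequality
$\sup_I|f|\le|I|^{-1}\int_I|f|+\int_I|f'|$ for an interval $I$.
\end{proof}

\begin{theorem}\label{t4.7}
There exist a closed ball $K\subset\rr^4$, a constant $c_0\in(0,\infty)$ and
smooth $\ca_0$-free fields $u_j$ on $\TT^4$ such that
$\|\dist(u_j,K)\|_{L^p(\TT^4)}\to0$ for every $p\in[1,\infty)$, whereas, for
all large $j$ and every $\ca_0$-free field $v$ with
$\|v\|_{L^\infty(\TT^4)}\le\sqrt j$,
$$\|u_j-v\|_{L^1(\TT^4)}\ge c_0.$$
\end{theorem}

\begin{proof}
Fix $j\ge2$. We use two steps.

\emph{Step 1. The field $u_j$.} Given $m\in\nn$ and a point $(s_0,t_0)$, let
$b_k:=mj^k$ and $c_k:=mj^{j+1-k}$ for $1\le k\le j$. Let $P_k$ be the closed
rectangle with center $(s_0,t_0)$ and side lengths $1/b_k$ and $1/c_k$. These
rectangles have the same area $\omega$. We call $X:=\bigcup_kP_k$ a
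\emph{cross}, and set $\mathfrak n:=\sum_k\mathbf 1_{P_k}$. The indices $k$
for which $P_k$ contains a given point are consecutive, and
$|P_k\cap P_{k+i-1}|=j^{1-i}\omega$. Thus
$|\{\mathfrak n\ge i\}|\le j^{2-i}\omega$, and
\begin{equation}\label{e4.5}
\frac{j\omega}2\le|X|\le j\omega,\qquad
\int_{\{\mathfrak n\ge2\}}\mathfrak n^p\le C_{(p)}\omega.
\end{equation}
For fixed $j$, all crosses are homothetic. By the Vitali covering theorem,
$(0,1)^2$ contains a finite family of disjoint crosses of total area at least
$1/2$.

Fix a real $\beta\in C_c^\infty((-1/2,1/2))$ with $\beta(0)=1$. For each
cross $X$ of the family, let
$$f_X:=\sum_{k=1}^j\frac{\cos(2\pi(b_kx+c_ky))}{b_kc_k}\,
\beta(b_k(s-s_0))\,\beta(c_k(t-t_0)),$$
and put $u_j:=\sum_X{\mathcal D}f_X$. There is an absolute constant $C_1$
such that $|u_j|\le C_1\mathfrak n$ over each cross, and $u_j=0$ elsewhere.
Let $K:=\{z:\ |z|\le C_1\}$. By \eqref{e4.5},
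$\int_{\TT^4}\dist(u_j,K)^p\le C_{(p)}/j$.

\emph{Step 2. The lower bound.} By mollification, we may assume that $v$ is
smooth. Fix a cross $X$ of the family. On the slice $(s,t)=(s_0,t_0)$, the
first component of $u_j$ has Fourier coefficient $-2\pi^2$ at each of the $j$
frequencies $(b_k,c_k)$. By the Cauchy--Schwarz and Bessel inequalities, the
moduli of the corresponding coefficients of $v$ add up to at most
$\sqrt j\,\|v\|_{L^\infty}\le j$. We apply Lemma \ref{l4.6} to $u_j-v$ on
each $P_k$ and sum over $k$. In view of \eqref{e4.5}, this gives
\begin{align*}
j\omega\ls\int_{\TT^2\times X}\mathfrak n\,|u_j-v|
&\le\int_{\TT^2\times X}|u_j-v|
+\int_{\{\mathfrak n\ge2\}}\mathfrak n\big(C_1\mathfrak n+\sqrt j\big)\\
&\ls\int_{\TT^2\times X}|u_j-v|+\sqrt j\,\omega.
\end{align*}
For large $j$, the last term can be absorbed, and so
$|X|\ls\int_{\TT^2\times X}|u_j-v|$. Summation over the family proves the
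theorem.
\end{proof}

\section{Some applications\label{s5}}

In this section, we extend to operators of constant rank two consequences
which \cite{z92,m99} derive for gradients.

\subsection{$\ca$-quasiconvex hulls}

Let $\ct$ be the space of all smooth $\ca$-free fields on $\TT^n$ with mean
zero. We use the following notions from \cite{fm99,cmo20,s22}.

\begin{definition}\label{d5.1}
A continuous function $f:\rr^N\to\rr$ is \emph{$\ca$-quasiconvex} if
$f(z)\le\int_{\TT^n}f(z+w)$ for all $z\in\rr^N$ and $w\in\ct$. For a compact
set $E\subset\rr^N$, let $E^{(\infty)}$ be the set of all $z$ such that
$f(z)\le\max_Ef$ for every $\ca$-quasiconvex $f$. For $p\in[1,\infty)$, let
$E^{(p)}$ be the zero set of
$$f_p(z):=\inf_{w\in\ct}\int_{\TT^n}\dist(z+w,E)^p.$$
\end{definition}

\begin{theorem}\label{t5.2}
If $\ca$ has constant rank, then $E^{(p)}=E^{(\infty)}$ for every compact set
$E\subset\rr^N$ and every $p\in[1,\infty)$.
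\end{theorem}

\begin{proof}
H\"older's inequality gives $E^{(p)}\subset E^{(1)}$. Two inclusions remain.

\emph{Step 1. $E^{(1)}\subset E^{(\infty)}$.} Let $z\in E^{(1)}$, and choose
$w_j\in\ct$ with $\int_{\TT^n}\dist(z+w_j,E)\to0$. Apply Theorem \ref{t3.2}
to $z+w_j$, with $K$ the convex hull of $E$ and $\ez=p=1$. For large $j$, we
obtain uniformly bounded $\ca$-free fields $v_j$ with mean $z$ and
$\int_{\TT^n}\dist(v_j,E)\to0$. If $f$ is $\ca$-quasiconvex, then
$f(z)\le\int_{\TT^n}f(v_j)$, by mollification and bounded convergence. Since
$f$ is uniformly continuous on bounded sets, letting $j\to\infty$ gives
$f(z)\le\max_Ef$.

\emph{Step 2. $E^{(\infty)}\subset E^{(p)}$.} The function $f_p$ vanishes on
$E$, and it is continuous because $f_p^{1/p}$ is $1$-Lipschitz. It suffices
to show that it is $\ca$-quasiconvex. For first order operators this is in
\cite{fm99}; here is the argument in our setting.

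Let $z\in\rr^N$, $w\in\ct$ and $\tau\in(0,1)$. Divide $[0,1]^n$ into cubes
$P_i$, with centers $x_i$, so small that $|w-w(x_i)|\le\tau$ on $P_i$. Let
$z_i:=z+w(x_i)$, and choose $w_i\in\ct$ with
$\int_{\TT^n}\dist(z_i+w_i,E)^p\le f_p(z_i)+\tau$. Dividing the Fourier
coefficients of $w_i$ at $\xi\ne0$ by $Q(2\pi\ii\xi)$, we obtain $W_i\in\ct$
with $\cb W_i=QW_i=w_i$. Let $\eta_i$ be smooth and compactly supported in
the interior of $P_i$, with $0\le\eta_i\le1$. For $t\in\nn$, \eqref{e2.2}
gives
$$w+\sum_i\cb\big(t^{-\ell}\eta_iW_i(t^{\vec a}\cdot)\big)
=w+\sum_i\eta_iw_i(t^{\vec a}\cdot)+O(1/t),$$
and the periodic extension of this field belongs to $\ct$. We use it in the
definition of $f_p(z)$, let $t\to\infty$, and then let
$\eta_i\to\mathbf 1_{P_i}$. By Minkowski's inequality,
$$f_p(z)^{1/p}\le\tau+\Big(\sum_i|P_i|\,[f_p(z_i)+\tau]\Big)^{1/p}.$$
As $\tau\to0$, this becomes $f_p(z)\le\int_{\TT^n}f_p(z+w)$.
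\end{proof}

\begin{remark}\label{r5.3}
The equality $E^{(1)}=E^{(\infty)}$ was known for gradients \cite{z92}, for
closed forms \cite{s22}, and for divergence-free symmetric matrix fields in
three dimensions \cite{bgs23}. Theorem \ref{t5.2} answers the question of
\cite{cmo20} in every dimension and for every operator of constant rank.
\end{remark}

\subsection{Young measures with bounded support}

A sequence $\{u_j\}_{j\in\nn}$ on a bounded open set $D$ \emph{generates} a
measurable family $\{\mu_x\}_{x\in D}$ of probability measures on $\rr^N$ if,
for every $f\in C_c(\rr^N)$, the functions $f(u_j)$ converge weakly-$*$ in
$L^\infty(D)$ to $x\mapsto\int f\,d\mu_x$.

\begin{theorem}\label{t5.4}
Let $\ca$ have constant rank, let $D\subset\rn$ be open and bounded, and let
$K\subset\rr^N$ be compact and convex. Suppose that $\{\mu_x\}_{x\in D}$ is
generated by an equi-integrable sequence of $\ca$-free fields, and that
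$\supp\mu_x\subset K$ for almost every $x$. Let $u(x):=\int z\,d\mu_x(z)$.
Then $\{\mu_x\}_{x\in D}$ is generated by $\ca$-free fields $v_j$ such that
$\|\dist(v_j,K)\|_{L^\infty(D)}\to0$ and $v_j-u$ has compact support in $D$.
\end{theorem}

\begin{proof}
Let $\{u_j\}_{j\in\nn}$ be the given sequence. By equi-integrability,
$f(u_j)$ converges weakly in $L^1(D)$ to $x\mapsto\int f\,d\mu_x$ for every
continuous $f$ of at most linear growth. Hence $u_j\to u$ weakly and
$\int_D\dist(u_j,K)\to0$. The fields $v_j$ of Theorem \ref{t3.5}(ii) satisfy
$\|u_j-v_j\|_{L^1(D)}\to0$, and therefore generate the same family.
\end{proof}

\begin{remark}\label{r5.5}
In particular, if the measures $\mu_x$ are supported in a common bounded set
and are generated by $\ca$-free fields bounded in $L^p(D)$ for some
$p\in(1,\infty)$, then they are generated by $\ca$-free fields bounded in
$L^\infty(D)$.
\end{remark}

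\begin{thebibliography}{99}
\small

\bibitem{af84} E. Acerbi and N. Fusco, Semicontinuity problems in the
calculus of variations, Arch. Rational Mech. Anal. 86 (1984), 125--145.

\bibitem{ba77} J. M. Ball, Convexity conditions and existence theorems in
nonlinear elasticity, Arch. Rational Mech. Anal. 63 (1977), 337--403.

\bibitem{bgs23} L. Behn, F. Gmeineder and S. Schiffer, On symmetric
div-quasiconvex hulls and divsym-free $L^\infty$-truncations, Ann. Inst.
H. Poincar\'e C Anal. Non Lin\'eaire 40 (2023), 1267--1317.

\bibitem{b92} J. Bourgain, Some consequences of Pisier's approach to
interpolation, Israel J. Math. 77 (1992), 165--185.

\bibitem{b03} M. Bownik, Anisotropic Hardy spaces and wavelets, Mem. Amer.
Math. Soc. 164 (2003), no. 781.

\bibitem{bdf12} D. Breit, L. Diening and M. Fuchs, Solenoidal Lipschitz
truncation and applications in fluid mechanics, J. Differential Equations
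253 (2012), 1910--1942.

\bibitem{bds13} D. Breit, L. Diening and S. Schwarzacher, Solenoidal
Lipschitz truncation for parabolic PDEs, Math. Models Methods Appl. Sci. 23
(2013), 2671--2700.

\bibitem{c77} A.-P. Calder\'on, An atomic decomposition of distributions in
parabolic $H^p$ spaces, Adv. Math. 25 (1977), 216--225.

\bibitem{cmo20} S. Conti, S. M\"uller and M. Ortiz, Symmetric
div-quasiconvexity and the relaxation of static problems, Arch. Ration. Mech.
Anal. 235 (2020), 841--880.

\bibitem{cu24} E. Curc\u a, On the interpolation of the spaces
$W^{l,1}(\rr^d)$ and $W^{r,\infty}(\rr^d)$, Rev. Mat. Iberoam. (2024),
DOI 10.4171/RMI/1447.

\bibitem{frs74} C. Fefferman, N. M. Rivi\`ere and Y. Sagher, Interpolation
between $H^p$ spaces: the real method, Trans. Amer. Math. Soc. 191 (1974),
75--81.

\bibitem{fm99} I. Fonseca and S. M\"uller, $\ca$-quasiconvexity, lower
semicontinuity, and Young measures, SIAM J. Math. Anal. 30 (1999),
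1355--1390.

\bibitem{g21} D. Gallenm\"uller, M\"uller--Zhang truncation for general
linear constraints with first or second order potential, Calc. Var. Partial
Differential Equations 60 (2021), Paper No. 118.

\bibitem{h83} L. H\"ormander, The Analysis of Linear Partial Differential
Operators II, Springer, Berlin, 1983.

\bibitem{kk13} S. Kislyakov and N. Kruglyak, Extremal Problems in
Interpolation Theory, Whitney--Besicovitch Coverings, and Singular Integrals,
Birkh\"auser, Basel, 2013.

\bibitem{l77} F.-C. Liu, A Luzin type property of Sobolev functions, Indiana
Univ. Math. J. 26 (1977), 645--651.

\bibitem{lyy16} J. Liu, D. Yang and W. Yuan, Anisotropic Hardy-Lorentz spaces
and their applications, Sci. China Math. 59 (2016), 1669--1720.

\bibitem{lm05} Z. Lou and A. McIntosh, Hardy space of exact forms on $\rr^N$,
Trans. Amer. Math. Soc. 357 (2005), 1469--1496.

\bibitem{m99} S. M\"uller, A sharp version of Zhang's theorem on truncating
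sequences of gradients, Trans. Amer. Math. Soc. 351 (1999), 4585--4597.

\bibitem{m99b} S. M\"uller, Variational models for microstructure and phase
transitions, in: Calculus of Variations and Geometric Evolution Problems,
Lecture Notes in Math. 1713, Springer, Berlin, 1999, 85--210.

\bibitem{mu81} F. Murat, Compacit\'e par compensation: condition n\'ecessaire
et suffisante de continuit\'e faible sous une hypoth\`ese de rang constant,
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 8 (1981), 69--102.

\bibitem{r19} B. Rai\c t\u a, Potentials for $\ca$-quasiconvexity, Calc. Var.
Partial Differential Equations 58 (2019), Paper No. 105.

\bibitem{sa35} S. Saks, On the strong derivatives of functions of intervals,
Fund. Math. 25 (1935), 235--252.

\bibitem{s22} S. Schiffer, $L^\infty$-truncation of closed differential
forms, Calc. Var. Partial Differential Equations 61 (2022), Paper No. 135.

\bibitem{sv92} V. \v Sver\'ak, Rank-one convexity does not imply
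quasiconvexity, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

\bibitem{z92} K. Zhang, A construction of quasiconvex functions with linear
growth at infinity, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 19 (1992),
313--326.

\end{thebibliography}

\end{document}
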